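\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\BA}{\mathbb A}\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}
\newcommand{\BM}{\mathbb M}\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}\newcommand{\CQ}{\mathcal Q}\newcommand{\CY}{\mathcal Y}
\newcommand{\sM}{\mathscr M}\newcommand{\sZ}{\mathscr Z}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fn}{\mathfrak n}
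\newcommand{\fU}{\mathfrak U}\newcommand{\fY}{\mathfrak Y}
\newcommand{\diam}{\Diamond}\newcommand{\red}{\mathrm{red}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Mat}{\mathrm{Mat}}\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\br}{\breve}\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{On integral local Shimura varieties of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scholze's integral moduli space of $p$-adic shtukas is defined for every local Shimura datum $(G,b,\mu)$ and every smooth affine model $\CG$ of $G$. We prove that it is representable in this generality, for all primes $p$. It is the adic space obtained from a flat formal scheme, locally formally of finite type, by removing a closed formal subscheme of the special fiber. It follows that local Shimura varieties have normal formal models at all levels.

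If $\CG$ is quasi-parahoric, nothing is removed and the formal scheme is normal, as conjectured by Scholze. We also prove a converse. If $b$ is basic and the conjugates of $\mu$ generate the cocharacter lattice up to index prime to $p$, then the moduli space is a formal scheme only for quasi-parahoric $\CG$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A local Shimura datum $(G,b,\mu)$ over $\BQ_p$, with reflex field $E$, determines a tower of smooth rigid spaces $\Sht_K(G,b,\mu)$ over $\br E$, indexed by the compact open subgroups $K\subset G(\BQ_p)$. Integral structures on this tower come from integral structures on $G$. Every smooth affine model $\CG$ of $G$ gives a $v$-sheaf $\CM^{\rm int}_{\CG,b,\mu}$ of $\CG$-shtukas over $O_{\br E}$, cf.\ \cite[\S25.1]{SW}. We ask what kind of space this is.

For quasi-parahoric $\CG$, Scholze conjectured that it is a normal formal scheme, flat and locally formally of finite type. Scholze and Weinstein \cite{SW} deduced this from the theory of Rapoport--Zink spaces in the EL case and in many PEL cases. Pappas and Rapoport \cite[Thm.~2.5.4]{PR} proved it for data of abelian type when $p\ne2$, and in certain cases of type $A$ and $C$ when $p=2$. Beyond abelian type, the formal completions at closed points were represented by Bartling \cite{Ba} and Ito \cite{It2} at hyperspecial level, and by Takaya \cite{Ta1} for parahorics contained in a hyperspecial subgroup. The conjecture at hyperspecial level was announced by Lee and Madapusi, cf.\ \cite{Ta1}. Less is known at deeper level. Takaya \cite{Ta2} studies models of depth zero. Over function fields, Bieker \cite{Bi} shows that the level maps for deep Bruhat--Tits group schemes need not be proper, and he compactifies them.

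In this paper we treat all smooth models $\CG$, all local Shimura data and all primes. Thus $\CG$ may be a Bruhat--Tits, Moy--Prasad or congruence group scheme of any depth. One cannot expect a formal scheme here. For instance, take $G=\BG_m$, $\mu={\rm id}$ and $\CG(\br\BZ_p)=1+p\br\BZ_p$. Then the $v$-sheaf is non-empty, but it has no points in characteristic $p$. What is true is that
\[
\CM^{\rm int}_{\CG,b,\mu}\simeq(\ov\sM{}^{\rm ad}\setminus\sZ^{\rm ad})^\diam ,
\]
where $\ov\sM$ is a flat formal scheme, locally formally of finite type, and $\sZ$ is a closed formal subscheme of its special fiber. The quasi-parahoric case, in which $\sZ=\emptyset$, is the first step of the proof. We then show, under a hypothesis on $\mu$, that for basic $b$ no other smooth model gives a formal scheme. This is a counterpart for shtukas of Richarz's characterization of parahoric group schemes by the ind-properness of their affine Grassmannians \cite{Ri}.

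The proofs use neither $p$-divisible groups nor the classification of reductive groups. They rest on the purity theorem of Ansch\"utz \cite{An}, and on the representability and normality of parahoric local models \cite{AGLR}, \cite{GL}. Several ideas are borrowed. The description of shtukas by matrices follows Gleason \cite{Gl2}. Rigidity modulo $[\epsilon]-1$ is familiar from Wach modules \cite{Wa}, and the way in which minusculeness makes Frobenius contracting is as in \cite{It1}, \cite{It2}. Our normal form is a non-commutative version of Zink's construction of the formal group of a display \cite{Zi}. Quotients are formed by slicing, as in \cite{SGA3}, \cite{KM}. Taking the closure of the generic fiber in a space of level structures is the approach of \cite{Bi} and \cite{Ta1}.

Two questions are left open. We do not compare the completed local rings with those of the local model, as \cite[Thm.~2.5.5]{PR} does for abelian type. Also, for general $\CG$ we obtain only weak normality.

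\section{Statements of the main results}

\subsection{The functor}
Let $(G,b,\mu)$ be a local Shimura datum with the conventions of \cite[\S2.1]{PR}. So $\mu$ is minuscule and $[b]\in B(G,\mu^{-1})$. Put $O=O_{\br E}$, with residue field $k$. A \emph{smooth model} of $G$ is a smooth affine group scheme $\CG$ over $\BZ_p$ with generic fiber $G$. Its special fiber may be disconnected.

Let $\BM_\CG$ be the smallest closed subsheaf of the Beilinson--Drinfeld Grassmannian $\Gr_{\CG}$ over $\Spd O$ which contains the flag variety $X_\mu^\diam$. It is stable under the positive loop group (Proposition \ref{locmod}). We write $\CM_\CG=\CM^{\rm int}_{\CG,b,\mu}$ for the $v$-sheaf of \cite[Def.~25.1.1]{SW}, \cite[Def.~2.4.1]{PR}. A $T$-valued point consists of an untilt over $O$, a $\CG$-shtuka on $\CY_{[0,\infty)}(T)$ with one leg at the untilt and bounded by $\BM_\CG$, and a framing by $b$ on $\CY_{[r,\infty)}(T)$ for $r\gg0$.

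The group $\CG(\br\BZ_p)$ is bounded and Frobenius stable, so it fixes a Frobenius invariant point of the extended building. By \cite[1.7.6]{BT}, the identity of $G$ therefore extends to a homomorphism $\CG\to\CH$ with $\CH$ quasi-parahoric.

\subsection{The main results}
All formal schemes below are separated and locally formally of finite type over $O$.

\begin{theorem}\label{main}
Let $p$ be any prime, $(G,b,\mu)$ any local Shimura datum and $\CG$ any smooth model of $G$. Choose $\CG\to\CH$ as above.
\begin{itemize}
\item[1)] $\CM_\CH$ is represented by a normal flat formal scheme $\sM_\CH$.
\item[2)] There are a weakly normal flat formal scheme $\ov\sM_\CG$, a proper morphism $\ov\sM_\CG\to\sM_\CH$ which is finite \'etale on rigid generic fibers, and a closed formal subscheme $\sZ\subset\ov\sM_\CG\otimes_Ok$, such that
\[
\CM_\CG\simeq(\ov\sM{}_\CG^{\rm ad}\setminus\sZ^{\rm ad})^\diam
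\]
over $\CM_\CH$. In particular, $\CM_\CG$ is represented by a locally noetherian adic space which is flat over $O$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{levels}
For every compact open subgroup $K\subset G(\BQ_p)$, the space $\Sht_K(G,b,\mu)$ is the generic fiber of a normal flat formal scheme. If $K\subset\CH(\BZ_p)$ with $\CH$ quasi-parahoric, this formal scheme can be chosen finite over $\sM_\CH$.
\end{corollary}

\begin{theorem}\label{converse}
Assume that, in the cocharacter lattice of a maximal torus, the conjugates of $\mu$ under the Weyl group and the Galois group generate a subgroup of finite index prime to $p$. For a smooth model $\CG$, the following are equivalent:
\begin{itemize}
\item[1)] $\CG$ is quasi-parahoric;
\item[2)] $\CM^{\rm int}_{\CG,b,\mu}$ is represented by a formal scheme for every $[b]\in B(G,\mu^{-1})$;
\item[3)] $\CM^{\rm int}_{\CG,b,\mu}$ is represented by a formal scheme for the basic $[b]\in B(G,\mu^{-1})$.
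\end{itemize}
\end{theorem}

The hypothesis holds for $(\GL_n,\mu_d)$ with $0<d<n$ and $p\nmid d$, for the Siegel datum, and for absolutely simple adjoint groups of type $E_6$ or $E_7$ with $\mu\ne1$. Some hypothesis is needed, since for $\mu=1$ every smooth model gives a formal scheme.

\subsection{The plan of the proof}
After the preliminaries of \S\ref{s:prelim}, there are four steps.

\emph{Step 1} (\S\ref{s:finite}). Over the absolute integral closure of a chart of the local model, we construct a framed $\CH$-shtuka whose matrix is fixed by an open subgroup of the Galois group modulo $[\epsilon^{1/p}]-1$.

\emph{Step 2} (\S\ref{s:qp}). With this shtuka as origin, we put coordinates on a torsor over $\CM_\CH$ under a formal group. We then divide by the group.

\emph{Step 3} (\S\ref{s:level}). We embed $\CM_\CG$ in a projective bundle over $\CM_\CH$ which is defined in the tilt. We untilt the closure of the generic fiber by approximation, and we show that the generic fiber is dense in $\CM_\CG$.

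\emph{Step 4} (\S\ref{s:conv}). We prove Theorem \ref{converse} by testing on shtukas which come from a maximal torus.

\section{Preliminaries}\label{s:prelim}

\subsection{Formal schemes and $v$-sheaves}
A \emph{point} of a $v$-sheaf over $\Spd O$ is a point with values in $\Spa(C,O_C)$, with $C$ algebraically closed. Its characteristic is that of the untilt $C^\sharp$. We use the following facts.

\smallskip
(V1) A proper morphism which is surjective, injective or bijective on points is respectively a $v$-cover, a closed immersion or an isomorphism \cite[\S17.4]{SW}. Hence two proper surjections from a separated $v$-sheaf are isomorphic if they have the same fibers on points.

\smallskip
(V2) A $v$-sheaf is \emph{topologically flat} if its generic fiber is dense. This holds for flat formal schemes \cite[Lem.~3.4.2]{PR1}. It passes from the target to the source of an open morphism, and from the source to the target of a surjective one. Universal openness can be checked on a $v$-cover of the target, and it holds for cohomologically smooth morphisms \cite[Props.~12.9, 23.11]{Sch}.

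\smallskip
A \emph{special ring} is a complete noetherian adic $O$-algebra $R$ which is formally of finite type. It is excellent. We denote its largest ideal of definition by $I_R$. Every prime ideal of $R$ is the support of a point of $\Spd R$. A \emph{special domain} is a special ring which is a normal domain, flat over $O$.

Weak normalization does not change the associated $v$-sheaf, by (V1). Weak normality is preserved by regular base change \cite{Ma}, in particular by completion and by \'etale localization.

\begin{lemma}\label{ff}
If $R$ is a weakly normal flat special ring, then $\CO^{\sharp+}(\Spd R)=R$. The functor $\fY\mapsto\fY^\diam$ is fully faithful on weakly normal flat formal schemes.
\end{lemma}

\begin{proof}
The normal case is \cite[Prop.~18.4.1]{SW}. In general, a function on $\Spd R$ gives an element $f$ of the normalization of $R$ which is constant on the fibers over points of $\Spd R$. Then $R\to R[f]$ is a birational universal homeomorphism, so $f\in R$. This proves the affine case. The general case follows, since morphisms of $v$-sheaves commute with specialization \cite[\S4]{Gl1}.
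\end{proof}

\begin{lemma}\label{groupoid}
Let $\Spf N_2\rightrightarrows\Spf N_1$ be a finite locally free groupoid with $N_1$ special, and let $B\subset N_1$ be the ring of invariants. Then $B$ is special, $N_1$ is finite and adic over $B$, and the fibers of $\Spd N_1\to\Spd B$ on points are the orbits.
\end{lemma}

\begin{proof}
By finiteness this is also a groupoid of affine schemes. By \cite[V, Thm.~4.1]{SGA3} and \cite[Prop.~5.1]{KM}, each $f\in N_1$ is a root of its characteristic polynomial, which has coefficients in $B$, and the geometric fibers of $\Spec N_1\to\Spec B$ are the orbits. If $f\in I_{N_1}$, the non-leading coefficients lie in $I_{N_1}$. Apply this to generators of $I_{N_1}$ and to lifts of generators of the $k$-algebra $N_1/I_{N_1}$. The coefficients define a continuous map $O\langle u_1,\dots,u_i\rangle[[v_1,\dots,v_j]]\to B$, and $N_1$ is finite and adic over its source. Hence so is $B$.
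\end{proof}

\begin{lemma}\label{glue}
Let $\fU$ be a weakly normal flat formal scheme and $\fU^\diam\to Y$ a surjection of $v$-sheaves. Assume that each projection $\fU^\diam\times_Y\fU^\diam\to\fU^\diam$ is represented by an \'etale morphism of formal schemes. Then $Y$ is represented by a formal algebraic space $\fY$ with \'etale cover $\fU$. If the perfection of $\fY_\red$ is a separated scheme, then $\fY$ is a formal scheme.
\end{lemma}

\begin{proof}
By Lemma \ref{ff} we get an \'etale equivalence relation on $\fU$. It restricts to each infinitesimal neighborhood of $\fU_\red$. The quotients are algebraic spaces, and $\fY$ is their union. For the last assertion, recall that an algebraic space which receives an integral surjection from an affine scheme is affine \cite[Thm.~8.1]{Ry}.
\end{proof}

\subsection{The group $\CH$}
Fix a quasi-parahoric model $\CH$ and a closed immersion $\CH\subset\GL_d$. Put $n=\dim G$. For an ideal $\fa$ of a $\BZ_p$-algebra $A$, put $K(\fa)=\ker(\CH(A)\to\CH(A/\fa))$. Fix a morphism $\CH\to\BA^n$ which sends $1$ to $0$ and is \'etale along the unit section. If $\fa$ is henselian, its inverse is a natural bijection
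\[
e:\fa^{\oplus n}\longrightarrow K(\fa).
\]
In complete situations $e$ is given by power series over $\BZ_p$. Recall that subideals and quotients of henselian ideals are henselian. In particular, surjections of henselian ideals induce surjections on the groups $K(\cdot)$.

By \cite{AGLR} and \cite{GL}, cf.\ \cite[\S2.3]{PR}, we have $\BM_\CH=M^\diam$ for a normal flat projective $O$-scheme $M$. The positive loop group acts on it through $\CH$. The perfection of $M_k$ is the admissible locus in the Witt vector affine Grassmannian $\Gr^W_\CH$. We write $[h]$ for the point of an affine Grassmannian defined by a loop $h$. Let
\[
X=\{[g]\in\Gr^W_\CH\mid[(g^{-1}b\phi(g))^{-1}]\in M_k\}
\]
be the affine Deligne--Lusztig variety. It is a separated perfect scheme, locally perfectly of finite type \cite[\S3.3]{PR}.

\subsection{Framed pairs}
In the following, $T=\Spa(P,P^+)$ is a product of points as in \cite[Prop.~3.2.2]{PR}, with an untilt over $O$. Such $T$ form a basis of the $v$-topology, so it suffices to describe sheaves and morphisms on them. Put
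\[
A_T=W(P^+),\qquad J_T=\bigcup\nolimits_\varpi[\varpi]A_T,\qquad\bar A_T=A_T/J_T,\qquad P_\red=P^+/P^{\circ\circ},
\]
where $\varpi$ runs through the pseudo-uniformizers. For a point we write $A_C$ and $J_C$. Let $\xi$ generate the kernel of $\theta:A_T\to P^{\sharp+}$. The ring $\bar A_T$ is $p$-torsion free with $p$-adic completion $W(P_\red)$, and in it $\xi$ is a unit multiple of $p$. Consequently
\begin{equation}\label{cart}
\CH(\bar A_T)=G(\bar A_T[1/p])\times_{G(W(P_\red)[1/p])}\CH(W(P_\red)).
\end{equation}
We use two known facts.

\smallskip
(a) We have $\CO(\CY_{[0,\infty]}(T))=A_T$, and every $\CH$-torsor on $\CY_{[0,\infty]}(T)$ is trivial \cite[Thm.~3.8]{Ke}, \cite{An}, \cite[Prop.~3.2.2]{PR}.

\smallskip
(b) Let $h\in\CH(A_T[1/\xi])$ and suppose that $[h^{-1}]=m\in\BM_\CH(T)=M(P^{\sharp+})$. Then $[h^{-1}]=m$ holds over all of $\Spd P^+$, and in particular in $\Gr_\CH^W(P_\red)$. This is the uniqueness of formalizations \cite[\S4]{Gl1}, \cite[Prop.~4.14]{AGLR}.

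\begin{definition}
A \emph{framed pair} over $T$ consists of $h\in\CH(A_T[1/\xi])$ with $[h^{-1}]\in\BM_\CH(T)$, and of $g\in G(\bar A_T[1/p])$ with $h=g^{-1}b\phi(g)$ in $G(\bar A_T[1/p])$. An element $\kappa\in\CH(A_T)$ acts by $(h,g)\cdot\kappa=(\kappa^{-1}h\phi(\kappa),g\kappa)$.
\end{definition}

The next lemma is a variant of \cite[Lem.~2.15, Thm.~2.33]{Gl2}.

\begin{lemma}\label{pairs}
The group $\CH(A_T)$ acts freely on the set of framed pairs, with quotient $\CM_\CH(T)$.
\end{lemma}

\begin{proof}
Let $(h,g)$ be a framed pair. Put $B_r=\CO(\CY_{[r,\infty]}(T))=A_T\langle[\varpi]/p^r\rangle[1/p]$ with $r$ large. It surjects onto $\bar A_T[1/p]$. For a representation $V$ of $G$, consider the operator $x\mapsto b\phi(x)h^{-1}$ on ${\rm End}(V)\otimes B_r$. Suppose that $x$ dies over $\bar A_T[1/p]$. Then the $p$-adic order of $\phi^i(x)$ grows exponentially in $i$, while the denominators contributed by $b$ and $h^{-1}$ grow linearly. So the operator is topologically nilpotent on such $x$, and it has a unique fixed point lifting $g$. By uniqueness, these fixed points are compatible with morphisms and tensor products. They define the unique $\rho\in G(B_r)$ which lifts $g$ and satisfies $h=\rho^{-1}b\phi(\rho)$. The trivial torsor, with Frobenius $h$ and framing $\rho$, is a point of $\CM_\CH(T)$.

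Conversely, given a point of $\CM_\CH(T)$, extend the shtuka to $\CY_{[0,\infty]}(T)$ by means of the framing. By (a) it comes from a framed pair. An isomorphism between the points attached to $(h',g')$ and $(h,g)$ is a section $\kappa$ of $\CH$ over $\CY_{[0,\infty)}(T)$ which is compatible with Frobenius and satisfies
\begin{equation}\label{rho}
\rho'=\rho\kappa .
\end{equation}
Such a $\kappa$ is unique and extends to $\CY_{[0,\infty]}(T)$. By (a) it lies in $\CH(A_T)$.
\end{proof}

Taking the class of $g$ over $W(P_\red)$ defines the specialization $\CM_\CH(T)\to X(P_\red)$.

\subsection{Absolute integral closures}
Let $R$ be a special domain. Let $R_\infty$ be its integral closure in an algebraic closure of its fraction field, and let $\Gamma$ be the Galois group. The $p$-adic completion $\tilde R$ of $R_\infty$ is a $p$-torsion free perfectoid ring. Put $A_R=W(\tilde R^\flat)$. Let $\fn$ be the radical of $I_RR_\infty$. Then $D_\infty=R_\infty/\fn$ is perfect, and the kernel of $A_R\to D_\infty$ is henselian.

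Put $\Spd R_\infty=\varprojlim\Spd R'$, over the finite $R$-subalgebras $R'\subset R_\infty$. The map $\Spd R_\infty\to\Spd R$ is a $v$-cover whose geometric fibers are the $\Gamma$-orbits. It is therefore universally open.

By a \emph{$p$-adic point} of $R_\infty$ we mean any $O$-homomorphism $R_\infty\to O_{C^\sharp}$, with no condition on $I_R$. We say that $h\in\CH(A_R[1/\xi])$ \emph{lifts} $m\in M(R_\infty)$ if $[h^{-1}]=m$ at all $p$-adic points. The $p$-adic points of characteristic $0$ separate the elements of $\tilde R$. Hence an element of $A_R[1/\xi]$ which has no pole at any of them lies in $A_R$.

\begin{lemma}\label{lift}
Let $m\in M(R)$, and assume that its image in $\Gr^W_\CH(D_\infty)$ comes from $G(W(D_\infty)[1/p])$. Then some $h\in\CH(A_R[1/\xi])$ lifts $m$.
\end{lemma}

\begin{proof}
Cover $\Spa(\tilde R^\flat[1/p^\flat],\tilde R^\flat)$ by a product of points $T$. Since $\tilde R$ is $p$-torsion free, $\tilde R\to P^{\sharp+}$ is a $p$-complete arc-cover. By (a) and (b), $m$ is given over $\Spd P^+$ by some $h_T\in\CH(A_T[1/\xi])$. Consider the ratio of the two pull-backs of $h_T$ to the perfectoid ring $P_2=P^{\sharp+}\wh\otimes_{\tilde R}P^{\sharp+}$. It has no pole at any point, so it lies in $\CH(W(P_2^\flat))$. It is thus a descent datum on the trivial torsor.

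Finite projective modules over $W((\cdot)^\flat)$, and exactness of sequences of such modules, satisfy $p$-complete arc-descent on perfectoid rings \cite{It1}, \cite[\S2]{Gu}. We obtain an $\CH$-torsor over $A_R$, and $h_T^{-1}$ descends to a trivialization of it over $A_R[1/\xi]$. By assumption the torsor is trivial over $D_\infty$. By Hensel's lemma it is trivial.
\end{proof}

\begin{lemma}\label{conj}
If $h$ lifts a point of $M(R_\infty)$, there is $c\in A_R[[Z_1,\dots,Z_n]]^{\oplus n}$ without constant term such that $h\,e(\xi Z)\,h^{-1}=e(c(Z))$.
\end{lemma}

\begin{proof}
The series exists over $A_R[1/\xi]$. We must exclude poles at $p$-adic points of characteristic $0$. There $h^{-1}\in G(B^+_{\rm dR})\mu(\xi)G(B^+_{\rm dR})$. An element of $G(B_{\rm dR}^+[[Z]])$ which is congruent to $1$ modulo $\xi$ lies in the big cell, and its root coordinates are divisible by $\xi$. Since $\mu$ is minuscule, its conjugates by $\mu(\xi)^{\pm1}$ are integral.
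\end{proof}

\section{Framed pairs of finite level}\label{s:finite}

\subsection{Elements of finite level}
Let $R$ be a special domain and $A=A_R$. Put $\epsilon=(1,\zeta_p,\dots)$ and
\[
\nu=[\epsilon^{1/p}]-1,\qquad\xi=\phi(\nu)/\nu,\qquad\fb_i=(p^i,\nu^i).
\]
The ideals $\nu A$ and $\fb_i$ are stable under $\Gamma$ and $\phi$, and $\Gamma$ acts on $A/\fb_i$ with open stabilizers. The ring $A/\nu$ is $p$-torsion free and $p$-adically complete, and $\xi\equiv p\bmod\nu$.

For $s\in R_\infty$, let $s^\flat$ denote any compatible system of $p$-power roots of $s$. Let $J\subset A$ be the $p$-saturation of the ideal generated by all $[s^\flat]$ with $s\in\fn$. It is henselian. The ring $\bar A=A/J$ is $p$-torsion free with $\bar A/p=D_\infty$, so the analogue of \eqref{cart} holds for it. In $\bar A$, the element $\xi$ is a unit multiple of $p$, and $\nu$ is divisible by $p$. Every $y\in(\Spd R_\infty)(T)$ induces a map $A\to A_T$ which sends $J$ into $J_T$.

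Let $A^f\subset A$ be the subring of elements whose class modulo $\nu$ is fixed by an open subgroup of $\Gamma$. It is $\phi$-stable and $p$-saturated, and it contains $W(k)$ and $\xi$. It also contains every $[s^\flat]$, because an element of $\Gamma$ which fixes $s$ multiplies $[s^\flat]$ by a power of $[\epsilon]$. Let $\bar A^f$ be the image of $A^f$ in $\bar A$.

\begin{lemma}\label{Af}
Let $i\ge1$.
\begin{itemize}
\item[(i)] $A=A^f+p^iA$ and $J\subset A^f+p^iJ$.
\item[(ii)] $\bar A^f$ is henselian along $p$, is $p$-saturated in $\bar A$, and has $p$-adic completion $W(D_\infty)$.
\item[(iii)] If $a\in A^f$, then $\gamma(a)-a\in\nu\fb_i$ for all $\gamma$ near $1$.
\end{itemize}
\end{lemma}

\begin{proof}
The ring $A/(p,\nu)$ is a quotient of $R_\infty/p$, so each of its elements is the image of some $[s^\flat]$. This gives the first part of (i). For the second part, let $a\in J$, write $p^ja=\sum[s_l^\flat]a_l$ with $s_l\in\fn$, and approximate the $a_l$ modulo $p^{i+j}$.

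The ring $A^f$ is a filtered union of $p$-adically complete rings, so $\bar A^f$ is henselian along $p$. By (i) we have $A^f/p=A/p$. Hence there are surjections $D_\infty\to\bar A^f/p\to\bar A/p=D_\infty$ whose composite is the identity. This gives (ii).

Finally, for $\gamma$ near $1$ we have $\gamma(a)-a\in\nu A\cap(p^i,\nu^{i+1})=\nu\fb_i$.
\end{proof}

\subsection{Rigidity}

\begin{definition}
A \emph{framed pair of finite level} over $R$ consists of $h\in\CH(A^f[1/\xi])$ lifting a point of $M(R_\infty)$, and of $g\in G(\bar A^f[1/p])$ with $h=g^{-1}b\phi(g)$ in $G(\bar A[1/p])$.
\end{definition}

Such a pair induces a framed pair $(h_y,g_y)$ for each $y\in(\Spd R_\infty)(T)$. Thus it defines a morphism $\Spd R_\infty\to\CM_\CH$.

\begin{proposition}\label{rigid}
Let $(h,g)$ be a framed pair of finite level and let $i\ge1$. The following hold for all $\gamma$ in an open subgroup of $\Gamma$.
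\begin{itemize}
\item[(i)] $\gamma(h)=\kappa_1h$ and $\gamma(g)=g\kappa_2$, with $\kappa_1,\kappa_2\in K(\nu\fb_i)$.
\item[(ii)] For every point $y$ of $\Spd R_\infty$ of characteristic $0$, there is $\kappa\in K(\fb_iA_C)$ with $(h_{y\gamma},g_{y\gamma})=(h_y,g_y)\cdot\kappa$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Choose $N$ such that $\xi^Nh^{\pm1}$ and $p^Ng^{\pm1}$ have entries in $A^f$ and $\bar A^f$ respectively. Take $j\gg i$, and $\gamma$ near $1$. Then $\gamma$ fixes the point lifted by $h$, so $\kappa_1=\gamma(h)h^{-1}$ lies in $\CH(A)$. By Lemma \ref{Af}(iii), $\xi^{2N}(\kappa_1-1)$ has entries in $\nu\fb_j$. The sequences $(\nu,\xi)$ and $(p,\xi)$ are regular, and the $\fb_j$ define the $(p,\xi)$-adic topology. Hence $\kappa_1\in K(\nu\fb_i)$.

Likewise, $g^{-1}\gamma(g)-1$ has entries in $p^{-2N}\nu\fb_j\bar A\subset p^i\nu\bar A$. So $g^{-1}\gamma(g)$ lifts to some $\kappa_2\in K(p^i\nu A)$.

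(ii) Put $\Phi(\kappa)=h\phi(\kappa)h^{-1}$. By Lemma \ref{conj}, $\Phi(e(\nu a))=e(c(\nu\phi(a)))$. So $\Phi$ maps $K(\nu\fa)$ into $K(\nu\phi(\fa))$ for every ideal $\fa$. We have
\[
(\gamma(h),\gamma(g))\cdot\kappa_2^{-1}=(\delta h,g),\qquad\delta=\kappa_2\kappa_1\Phi(\kappa_2)^{-1}\in K(\nu\fb_i).
\]
Both $h$ and $\delta h$ equal $g^{-1}b\phi(g)$ over $\bar A[1/p]$, so also $\delta\in K(J)$.

Now specialize at $y$. The ring $A_C/\nu$ embeds in $W(O_{C^\sharp})$ by \cite[Lem.~3.23]{BMS}, so it has no $[\varpi]$-torsion. Hence $\delta\in K(\nu[\varpi]A_C)$ for some $\varpi$, and $\Phi^l(\delta)\in K(\nu[\varpi]^{p^l}A_C)$. The product $z=\delta\,\Phi(\delta)\,\Phi^2(\delta)\cdots$ converges to an element of $K(\fb_iA_C)\cap K(J_C)$, and $z=\delta\Phi(z)$. This means that $(\delta h_y,g_y)=(h_y,g_y)\cdot z^{-1}$. Take $\kappa=z^{-1}\kappa_2$.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{exist}
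Let $m\in M(R)$ and $g_0\in G(W(D_\infty)[1/p])$. Assume that $[(g_0^{-1}b\phi(g_0))^{-1}]$ is the image of $m$ in $M(D_\infty)$. Then there is a framed pair $(h,g)$ of finite level such that $h$ lifts $m$ and $g$ maps into $g_0K(pW(D_\infty))$.
\end{proposition}

\begin{proof}
By Lemma \ref{Af}(ii) and the approximation theorem for smooth schemes over henselian pairs \cite[Prop.~5.4.21]{GR}, $G(\bar A^f[1/p])$ has dense image in $G(W(D_\infty)[1/p])$. Choose $g$ with image in $g_0K(pW(D_\infty))$, and put $b'=g^{-1}b\phi(g)$. The first congruence subgroup acts trivially on $M$, so $[b'^{-1}]$ is still the image of $m$ in $M(D_\infty)$.

Let $h_0$ lift $m$ (Lemma \ref{lift}). By \eqref{cart}, $b'h_0^{-1}\in\CH(\bar A)$. We lift this element to $\CH(A)$ and modify $h_0$ accordingly, so that $h_0=b'$ over $\bar A[1/p]$.

Choose $N$ with $\xi^Nh_0^{\pm1}\in\Mat_d(A)$. By Lemma \ref{Af}(ii), the entries of $\xi^Nh_0$ lie in $A^f+J$. By Lemma \ref{Af}(i), there is $\beta\in\Mat_d(A^f)$ which is congruent to $\xi^Nh_0$ modulo $p^{2N+1}J$. Over $A'=A/\nu$ we then have
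\[
p^{-N}\beta h_0^{-1}\in1+\Mat_d(pJA').
\]

Let $\mathfrak m$ be a complement to ${\rm Lie}\,\CH$ in $\Mat_d(\BZ_p)$. The map $(v,\kappa)\mapsto(1+v)\kappa$ from $\mathfrak m\times\CH$ to $\Mat_d$ is \'etale along $(0,1)$. So it induces a bijection $(\mathfrak m\otimes\fa)\times K(\fa)\to1+\Mat_d(\fa)$ for every henselian ideal $\fa$. With $\fa=pJA'$, write
\[
p^{-N}\beta=(1+v)\kappa h_0 .
\]
For $\gamma$ near $1$ we have, over $A'$, both $\gamma(\beta)=\beta$ and $\gamma(h_0)h_0^{-1}\in K(pA')$. Thus
\[
(1+v)\kappa=(1+\gamma(v))\cdot\gamma(\kappa)\gamma(h_0)h_0^{-1}.
\]
Uniqueness for $\fa=pA'$ gives $\gamma(v)=v$. So $\gamma$ fixes $\kappa h_0\in G(A'[1/p])$. Lift $\kappa$ to $K(pJ)$ and put $h=\kappa h_0$. Then $\xi^Nh^{\pm1}$ has entries in $A^f$, and $(h,g)$ is as required.
\end{proof}

\section{The quasi-parahoric case}\label{s:qp}

\subsection{A torsor under a formal group}\label{ss:torsor}
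For $U\to X$ \'etale, put $\CM_U(T)=\CM_\CH(T)\times_{X(P_\red)}U(P_\red)$. This is the \'etale formal neighborhood of \cite{Gl1}. \'Etale covers of $\Spec P_\red$ split, cf.\ the proof of \cite[Prop.~3.2.2]{PR}. Hence $\CM_U\to\CM_\CH$ is surjective if $U\to X$ is.

We can cover $X$ by connected affine \'etale schemes $U=\Spec D$ with two properties. First, $U\to X$ is given by some $g_U\in G(W(D)[1/p])$. Second, the morphism $m_U=[(g_U^{-1}b\phi(g_U))^{-1}]:U\to M$ lands in an affine open $M^\circ$.

Fix such a $U$, and a tuple $t_U\in D^r$ which generates $D$ up to perfection. Let $\Spf R$ be the completion of $M^\circ\times\BA^r$ along the closed image of $(m_U,t_U)$. Since $M$ is normal, $R$ is a special domain. The perfection of $R/I_R$ is $D$. Let $(h,g)$ be the pair given by Proposition \ref{exist} for the tautological $m\in M(R)$ and $g_0=g_U$.

Put $\xi'=\phi^{-1}(\xi)$. Consider the tuples $(h',g',u,t)$ such that
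\begin{itemize}
\item $(h',g')$ is a framed pair over $T$, and $u\in U(P_\red)$;
\item $g'$ maps into $g_U(u)K(pW(P_\red))$;
\item $t\in(P^{\sharp+})^r$ lifts $t_U(u)$.
\end{itemize}
Let $\CN(T)$ be the quotient of this set by $K(\xi'A_T)$. The map $\theta\phi$ identifies $K(pA_T+J_T)/K(\xi'A_T)$ with the group of $T$-points of the formal group $\wh\CH$. By Lemma \ref{pairs}, $\CN(T)\to\CM_U(T)$ is surjective, and its fibers are torsors under the $T$-points of
\[
\CF=\wh\CH\times\wh\BG_a^r=\Spf O[[s_1,\dots,s_{n+r}]].
\]
So $\CN$ is a $v$-sheaf and an $\CF^\diam$-torsor over $\CM_U$. Sending a tuple to $([h'^{-1}],t)$ defines a morphism $\CN\to\Spd R$. Indeed, $K(\xi A_T)$ acts trivially on $\BM_\CH(T)$, and by (b) the reduction of $[h'^{-1}]$ is $m_U(u)$.

\subsection{Normal forms}

\begin{proposition}\label{normal}
There are an open normal subgroup $\Gamma'\subset\Gamma$, with ring of invariants $R'\subset R_\infty$, and an isomorphism
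\[
\CN\times_{\Spd R}\Spd R'\simeq\Spd R'[[x_1,\dots,x_n]]
\]
over $\Spd R'$. For $y\in(\Spd R_\infty)(T)$ and $a\in(P^{\circ\circ})^n$, the class of $(e([a])h_y,g_y)$ has coordinates $x=\theta\phi([a])$.
\end{proposition}

\begin{proof}
Fix $y\in(\Spd R_\infty)(T)$, and let $\CN_y\subset\CN(T)$ be the fiber over its image in $\Spd R$. On $\CN_y$ the entries $u$ and $t$ are constant.

\smallskip
\emph{Step 1: the fiber.} Let $(h',g')$ represent an element of $\CN_y$. By \eqref{cart}, $g'^{-1}g_y$ lies in $K(p\bar A_T)$, which is the image of $K(\xi'A_T)$. So we may take $g'=g_y$. Then $h'h_y^{-1}$ lies in $\CH(A_T)$ and is trivial modulo $J_T$. Thus $h'=e(z)h_y$ with $z\in J_T^{\oplus n}$. The remaining freedom is the group $K(J_T\cap\xi'A_T)=K(\xi'J_T)$. By Lemma \ref{conj}, its element $e(\xi'a)$ acts by
\begin{equation}\label{action}
e(z)\longmapsto e(\xi'a)^{-1}\,e(z)\,e(c(\phi(a))).
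\end{equation}

\smallskip
\emph{Step 2: Witt vectors of the untilt.} Put $\Lambda=P^{\sharp+}$. This ring is reduced, so $W(\Lambda)$ is $p$-torsion free. Let $\vartheta:A_T\to W(\Lambda)$ be the homomorphism of $\delta$-rings which lifts $\theta\phi$. We have
\[
\vartheta\phi=F\vartheta,\qquad\vartheta([a])=[\theta\phi([a])],\qquad\vartheta(\nu)=0 .
\]
Moreover $\vartheta(\xi')=V(\eta)$ for a unit $\eta$, and $\vartheta(\xi)=p\eta$. Put $\Psi=\vartheta(h_y)\in G(W(\Lambda)[1/p])$.

Fix $\varpi$ and put $\omega=\theta\phi([\varpi])$. For $j\geq1$, let $\wh W_j\subset W(\Lambda)$ be the ideal of Witt vectors whose components lie in $\omega^j\Lambda$ and tend to $0$. Then $\wh W_i\wh W_j\subset\wh W_{i+j}$, and $\wh W_1$ is complete for this filtration. Taking components gives
\[
\wh W_j/\wh W_{j+1}=\bigoplus\nolimits_{l\ge0}\omega^j\Lambda/\omega^{j+1}\Lambda .
\]
Here $V$ is the shift, and $W(\Lambda)$ acts on the $l$-th summand through the $l$-th ghost component.

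We claim that for each $Z\in\wh W_1^{\oplus n}$ there are unique $w\in\wh W_1^{\oplus n}$ and $x\in(\omega\Lambda)^{\oplus n}$ with
\begin{equation}\label{nf}
e(Z)\,\Psi=e(Vw)\cdot e([x])\,\Psi\cdot F(e(Vw))^{-1}.
\end{equation}
By Lemma \ref{conj}, this equation reads $e(Z)=e(Vw)\,e([x])\,e(c'(w))^{-1}$, where $c'(w)=\vartheta(c)(\eta^{-1}w)$ is a power series over $W(\Lambda)$. Let $\psi$ be its linear part. If we change $(w,x)$ by $(w_1,x_1)\in\wh W_j^{\oplus n}\times(\omega^j\Lambda)^{\oplus n}$, then $Z$ changes by
\[
Vw_1-\psi w_1+[x_1]\pmod{\wh W_{j+1}}.
\]
This additive map is bijective on the $j$-th graded pieces. Indeed, $\psi$ preserves the summands, so one can solve from the highest summand downwards. The claim follows by completeness. We also see that if $Z$ is changed by an element congruent to $[x_1]$ modulo $\wh W_{j+1}$, then $x$ is changed by $x_1$ modulo $\omega^{j+1}$.

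\smallskip
\emph{Step 3: bijectivity.} For $z\in J_T^{\oplus n}$, choose $\varpi$ with $z\in[\varpi]A_T^{\oplus n}$, and let $\lambda(z)$ be the vector $x$ attached to $Z=\vartheta(z)$. It does not depend on $\varpi$. The elements $e(Vw)$ form a group, and $\vartheta$ maps $K(\xi'[\varpi]A_T)$ into this group. Hence $\lambda$ induces a map
\[
\lambda_y:\CN_y\longrightarrow(P^{\sharp\circ\circ})^n .
\]
For $z_1\in[\varpi]^jA_T^{\oplus n}$ we have $\vartheta(z_1)\equiv[\theta\phi(z_1)]\bmod\wh W_{j+1}$. Therefore
\begin{equation}\label{lin}
\lambda(z+z_1)\equiv\lambda(z)+\theta\phi(z_1)\pmod{\omega^{j+1}}.
\end{equation}
Surjectivity of $\lambda_y$ follows by successive approximation.

Suppose that $\lambda(z+z_1)=\lambda(z)$. By \eqref{lin}, $z_1\equiv\xi'a\bmod[\varpi]^{j+1}$ for some $a\in[\varpi]^jA_T^{\oplus n}$. Since $\phi(a)$ is divisible by $[\varpi]^{pj}$, the action \eqref{action} of $e(\xi'a)$ moves $z+z_1$ to an element congruent to $z$ modulo $[\varpi]^{j+1}$. Repeating this, we get a product which converges in $K(\xi'[\varpi]A_T)$ and moves $z+z_1$ to $z$. So $\lambda_y$ is injective. The $\lambda_y$ are natural in $T$, and they give the required isomorphism over $\Spd R_\infty$.

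\smallskip
\emph{Step 4: descent.} Choose $\Gamma'$ so that Proposition \ref{rigid}(i) holds with $i=1$, and let $\gamma\in\Gamma'$. Then $h_{y\gamma}=\kappa_1h_y$ and $g_{y\gamma}=g_y\kappa_2$, with $\vartheta(\kappa_1)=\vartheta(\kappa_2)=1$. The class of $(h',g_y)$ is also represented by $(\kappa_2^{-1}h'\phi(\kappa_2),g_{y\gamma})$. Passing from $y$ to $y\gamma$ thus changes neither $\Psi$ nor the left side $\vartheta(h')$ of \eqref{nf}. So $\lambda_{y\gamma}=\lambda_y$. The fibers of $\Spd R_\infty\to\Spd R'$ on points are the $\Gamma'$-orbits, and functions which agree at all points are equal. Hence $\lambda$ descends to $\Spd R'$. The last assertion is immediate from \eqref{nf}.
\end{proof}

By Lemma \ref{ff}, the finite group $\Gamma/\Gamma'$ acts on $N'=R'[[x]]$. Its ring of invariants $N$ is a special domain, by Lemma \ref{groupoid}. The proper surjections from $\Spd N'$ to $\CN$ and to $\Spd N$ both have the orbits as fibers. So $\CN=\Spd N$ by (V1). The perfection of $N/I_N$ is $D$.

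\subsection{The quotient}

\begin{proposition}\label{chart}
We have $\CM_U=\Spd B$ for a special domain $B$. The perfection of $B/I_B$ is $D$, and $\CM_U(T)\to U(P_\red)$ is the reduction map. The morphism $\Spd B_\infty\to\CM_\CH$ is given by a framed pair of finite level over $B$.
\end{proposition}

\begin{proof}
By Lemma \ref{ff}, the action of $\CF$ on $\CN$ is given by a homomorphism $\alpha:N\to N[[s]]$. Let $\bar\alpha:N\to(N/I_N)[[s]]$ be its reduction.

We first note that $\Spd(N/I_N)\to\CM_U$ is injective on points. A point $v\in U(O_C)$ of the source is represented by $(h_y,g_y)$, where $y$ factors through $D_\infty$. The framing $\rho$ of this pair is the image of $g$ in $G(W(O_C)[1/p])$, and $[\rho]$ is the image of $v$ in $X(O_C)$. Suppose that $v$ and $v'$ have the same image in $\CM_U$. By \eqref{rho} they have the same image in $X(O_C)$, and they agree at the closed point. Since $U\to X$ is \'etale, $v=v'$.

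As $\CF^\diam$ acts freely with quotient $\CM_U$, it follows that $\Spd(N/I_N)[[s]]\to\Spd N$ is injective on points. In particular, the preimage of $\Spd(N/I_N)$ is the locus $s=0$. So $\bar\alpha(I_N)$ generates an ideal with radical $(s)$, and $\bar\alpha$ is finite. By injectivity on points it is also radicial. Hence there are a power $q$ of $p$ and elements $f_i\in N$ with $\bar\alpha(f_i)=s_i^q$. Setting $s=0$ shows that $f_i\in I_N$. By Weierstrass division, $N[[s]]/(\alpha(f))$ is finite free over $N$, of rank $q^{n+r}$.

Put $N_1=N/(f)$. The pull-back of $\Spd N_1\to\CM_U$ to $\CN$ is $\Spd N[[s]]/(\alpha(f))$. Hence $\Spd N_1\to\CM_U$ is proper and surjective, and its equivalence relation is a finite free groupoid on $\Spf N_1$. By Lemma \ref{groupoid} and (V1), $\CM_U=\Spd B_1$, where $B_1$ is the reduced quotient of the ring of invariants. The groupoid is trivial on reduced loci, so the perfection of $B_1/I_{B_1}$ is $D$.

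By Lemma \ref{ff}, the surjection $\CN\to\CM_U$ gives an injection $B_1\to N$. So $B_1$ is a flat domain, and its normalization $B$ is contained in $N$. The elements of $B$ are $\CF$-invariant, because they lie in the fraction field of $B_1$. Thus $\CN\to\Spd B$ descends to a section of $\Spd B\to\Spd B_1$. The resulting endomorphism of $\Spd B$ comes from a $B_1$-algebra endomorphism of $B$, which must be the identity. Hence $\CM_U=\Spd B$.

Finally, $\Spec(N'/(f))_\red\to\Spec B$ is finite and surjective. So there is a $B$-homomorphism $\iota:N'\to B_\infty$ which kills $f$. Extend $\iota|_{R'}$ to $\iota:R_\infty\to B_\infty$. The induced map $A_R\to A_B$ respects $J$. It also respects $A^f$. Indeed, if $\gamma$ fixes $\iota(R'')$ for a finite normal $R$-subalgebra $R''\subset R_\infty$, then $\gamma\iota=\iota\gamma'$ for some $\gamma'$ which fixes $R''$. Choose $p$-th roots of the $\iota(x_i)$ and put $a_i=(\iota(x_i)^{1/p})^\flat$. Then $(e([a])\iota(h),\iota(g))$ is a framed pair of finite level over $B$. By the last assertion of Proposition \ref{normal}, it gives the morphism $\Spd B_\infty\to\Spd N'\to\CM_\CH$.
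\end{proof}

\subsection{Proof of Theorem \ref{main}, part 1)}
Let $U'\to U$ be \'etale. By Hensel's lemma, $\CM_{U'}$ is represented by the \'etale formal scheme over $\Spf B$ which lifts $U'$. Apply this to the fiber products over $X$ of the members of a cover by schemes $U$ as above. Lemma \ref{glue} then shows that $\CM_\CH$ is represented by a normal flat formal scheme $\sM_\CH$, whose reduced locus has perfection $X$. The formal schemes $\Spf B$ form an \'etale cover of it. \qed

\section{Arbitrary smooth models}\label{s:level}

\subsection{Reductions of the structure group}\label{ss:red}
Let $\CG\to\CH$ be as in Theorem \ref{main}. The ring $\CO(\CG)$ is generated by finitely many elements of $\CO(\CH)[1/p]$. So, as a functor on perfect rings, $\CG(W(\cdot))$ is a closed subgroup of $\CH(W(\cdot))$ which contains the $a$-th congruence subgroup for some $a\geq1$. Let $L=\CH(W_a(\cdot))$, let $L'\subset L$ be the image of $\CG(W(\cdot))$, and put $Q=L/L'$, with base point $q_0$. These are perfections of smooth $\BF_p$-schemes. By Chevalley's theorem, $Q$ is an orbit in a perfect projective space $\BP$ with a linear action of $L$. Let $\bar Q$ be its closure, and put $\partial=\bar Q\setminus Q$.

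We apply Beauville--Laszlo gluing along $p=0$. It shows that the reductions to $\CG$ of the trivial $\CH$-torsor on $\CY_{[0,\infty)}(T)$ are parametrized by $Q(P)$. Write $\CP_q$ for the reduction given by $q$. The reductions to $\CG$ of the universal torsor over $\CM_\CH$ form a bundle $\CQ\to\CM_\CH$ with fiber $Q$. It is open in the associated bundle $\bar\CQ$ with fiber $\bar Q$, which is proper over $\CM_\CH$.

\begin{lemma}\label{closed}
Let $h\in\CH(A_T[1/\xi])$ and $q_1,q_2\in Q(P)$. Then $h$ defines an isomorphism $\CP_{q_2}\to\CP_{q_1}$ away from the leg, meromorphic along the leg, if and only if $hq_2=q_1$ at all points of $T$ of characteristic $0$.
\end{lemma}

\begin{proof}
These are the points at which $\xi$ is a unit in $W(C)$, so the condition is necessary. Conversely, consider a representation of $\CG$. Locally, $h$ is given on the associated vector bundles by a matrix $\beta$ such that $p^j\xi^N\beta$ is regular for some $j$ and $N$. Suppose that $j>0$. Modulo $p$, this regular matrix vanishes wherever $\xi$ does not. Perfectoid Tate rings are uniform, so its product with $\xi$ is divisible by $p$. By induction $\xi^{N+j}\beta$ is regular.
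\end{proof}

The condition of the lemma is closed, and so is boundedness by $\BM_\CG$. Hence $\CM_\CG$ is a closed subsheaf of $\CQ$. Its fiber over a point of characteristic $0$, given by a framed pair $(h,g)$, is
\begin{equation}\label{lang}
\{q\in Q(C)\mid h\phi(q)=q\}.
\end{equation}

\subsection{Untilting a closure}
Let $B$ be a special domain with Galois group $\Gamma$. Put $S_\infty=\Spd B_\infty$ and $F_B=\tilde B^\flat[1/p^\flat]$. We write ${\rm dist}$ for the standard metric on projective space over a valued field, and we normalize $|p^\flat|=|p|=1/p$ in characteristic $0$. By compactness of the Berkovich spectrum, two disjoint sections in $\BP(F_B)$ have a distance which is bounded below, uniformly over all $p$-adic points of characteristic $0$.

\begin{proposition}\label{alg}
Let $Y$ be a $v$-sheaf over $\Spd B$, with subsheaves $\partial Y$ and $Y^0$. Suppose given an isomorphism $Y\times_{\Spd B}S_\infty\simeq\bar Q^\diam\times S_\infty$ with the following properties.
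\begin{itemize}
\item It carries $\partial Y$ to $\partial^\diam\times S_\infty$.
\item It carries $Y^0$ to the union of the graphs, over the generic fiber of $S_\infty$, of pairwise disjoint sections $q_1,\dots,q_l\in Q(F_B)$.
\item An open subgroup of $\Gamma$, acting on $Y\times_{\Spd B}S_\infty$, preserves each graph.
\end{itemize}
Then there are a weakly normal flat projective $B$-scheme $\fY$, with $\fY[1/p]$ normal and finite over $B[1/p]$, and a closed immersion $\wh\fY^\diam\to Y$ with generic fiber $Y^0$. Here $\wh\fY$ is the $I_B$-adic completion. The preimage of $\partial Y$ is given by a closed subscheme of $\fY\otimes_Ok$.
\end{proposition}

\begin{proof}
Write the line $q_j$ as the image of an idempotent matrix $e_j$ over $F_B$. Fix $\delta\in\BZ[1/p]$ with $0<\delta<1/10$. We compose the given isomorphism with a large negative power of the Frobenius of $\bar Q$. We may then assume that $|e_j|\le|p|^{-\delta}$, and that ${\rm dist}(q_i,q_j)\ge|p|^\delta$ everywhere for $i\neq j$.

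Using $\tilde B^\flat/p^\flat=B_\infty/p$, choose a matrix $e_j'$ over $B_\infty[1/p]$ with $p^\delta e'_j\equiv(p^\flat)^\delta e_j$. Then $e_j'^2-e_j'$ is divisible by $p^{1-2\delta}$. Choose an open normal subgroup $\Gamma'\subset\Gamma$ which preserves the graphs and fixes $p^\delta$ and the $e'_j$. Let $B'$ be its ring of invariants. Since $B'$ is $p$-adically complete, Newton's method gives an idempotent $e_j''$ over $B'[1/p]$ with $e_j''\equiv e_j'\bmod p^{1-3\delta}$. Its trace is non-zero and its second exterior power has norm $<1$, so it has rank one.

The image of $e''_j$ is a point $q_j'$ of projective space over $B'[1/p]$. Comparing a largest column of $e_j$ with the same column of $e_j''$, we find
\[
{\rm dist}(q_j',q_j^\sharp)\le|p|^{1/2}
\]
at all points of characteristic $0$. Here $\sharp$ is applied to homogeneous coordinates. In particular, the $q_j'$ are disjoint. Let $\fY'$ be the Zariski closure of their union in projective space over $B'$. Put $Y'=\wh{\fY'}{}^\diam\times_{\Spd B'}S_\infty$. It is topologically flat by (V2).

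Consider the closed subsheaf of $Y'\times\BP^\diam$ whose points $(q',q)$ satisfy the following conditions:
\[
{\rm dist}(q',q^\sharp)\le|p|^{1/2},\qquad\text{and}\quad q\in\{q_1,\dots,q_l\}\ \text{ if the characteristic is }0 .
\]
In characteristic $p$ they say that $q=q'$. In characteristic $0$ they say that $(q',q)=(q_j',q_j)$ for some $j$. By (V1), this subsheaf is the graph of a closed immersion $Y'\to\BP^\diam\times S_\infty$. By topological flatness, its image is the closure of the union of the graphs of the $q_j$. In particular, we get a morphism $Y'\to Y$. It is $\Gamma'$-invariant on the generic fiber, hence everywhere, since $Y$ is separated. So the immersion descends to a closed immersion
\[
\wh{\fY'}{}^\diam\longrightarrow Y\times_{\Spd B}\Spd B',
\]
whose image is the closure of the pull-back of $Y^0$. By the description in characteristic $p$, the preimage of $\partial Y$ is Zariski closed in $\fY'\otimes_Ok$.

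Replace $\fY'$ by its weak normalization. The group $\Gamma/\Gamma'$ preserves the image of the immersion. By Lemma \ref{ff} and formal GAGA, it acts on $\fY'$. Let $\fY$ be the weak normalization of the quotient. The fibers of $\wh{\fY'}{}^\diam\to Y$ on points are the orbits. By (V1) we obtain a closed immersion $\wh\fY^\diam\to Y$ with the stated properties.
\end{proof}

\subsection{The local model}

\begin{proposition}\label{locmod}
The $v$-sheaf $\BM_\CG$ is topologically flat, and it is stable under the positive loop group of $\CG$.
\end{proposition}

\begin{proof}
The reductions to $\CG$ of the universal modified torsor over $\BM_\CH$ form a bundle with fiber $Q$. By Lemma \ref{closed}, the preimage of $\BM_\CH$ in $\Gr_\CG$ is closed in this bundle. Its generic fiber $X_\mu^\diam$ is a section over the generic fiber of $\BM_\CH$.

Cover the $p$-adic completion of $M$ by \'etale charts $\Spf B$ to which Lemma \ref{lift} applies. If $h$ lifts the tautological point, then the section is given by $hq_0\in Q(F_B)$. Apply Proposition \ref{alg} with $l=1$. It shows that, over each chart, the topological closure of the section in the $\bar Q$-bundle is the $v$-sheaf of a flat formal scheme. Since $\BM_\CG$ is the intersection of this closure with the open $Q$-bundle, it is topologically flat.

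In a faithful representation, the lattices parametrized by $\BM_\CG$ have bounded poles. So a sufficiently deep congruence subgroup fixes them, and it suffices to consider the group $\CG_j=\CG(B^+_{\rm dR}/\xi^j)$ for large $j$. It is an iterated extension of $\CG^\diam$ by vector groups, hence universally open over $\Spd O$. Thus $\CG_j\times\BM_\CG$ is topologically flat. The action sends its generic fiber into the closed subsheaf $\BM_\CG$, and therefore sends all of it there.
\end{proof}

\subsection{Flatness}

\begin{proposition}\label{flat}
The $v$-sheaf $\CM_\CG$ is topologically flat.
\end{proposition}

\begin{proof}
Let $Z$ be the $v$-sheaf which classifies a point $q_2\in Q(P)$ together with a modification of $\CP_{q_2}$ along the leg, bounded by $\BM_\CG$. The trivializations of $\CP_{q_2}$ modulo $\xi^j$ form a $\CG_j$-torsor over $Q^\diam\times\Spd O$. This torsor is universally open over $\Spd O$, and for large $j$ its product with $\BM_\CG$ surjects onto $Z$. So $Z$ is topologically flat, by Proposition \ref{locmod}. Pushing out to $\CH$ gives a morphism $Z\to\BM_\CH$.

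Take $U$, $R$ and $(h,g)$ as in \S\ref{ss:torsor}. The map $\Spd R_\infty\to\BM_\CH$ is universally open, since $\Spd R$ is open in $(M\times\BA^r)^\diam$. Hence $Z_\infty=Z\times_{\BM_\CH}\Spd R_\infty$ is topologically flat. It classifies the triples $(y,q_1,q_2)$ such that $h_y$ is a bounded modification from $\CP_{q_2}$ to $\CP_{q_1}$.

Let $\mathcal K$ be the $v$-sheaf $T\mapsto K(J_T)$. Let $Y$ classify the triples $(y,\kappa,q)\in\Spd R_\infty\times\mathcal K\times Q^\diam$ such that the framed pair $(\kappa h_y,g_y)$, with the reduction $\CP_q$, is a point of $\CM_\CG$. By Step 1 in the proof of Proposition \ref{normal}, the sheaves $Y$ for varying $U$ cover $\CM_\CG$. Now $Y$ is the pull-back of $Z_\infty$ along
\[
\mathcal K\times Q^\diam\longrightarrow Q^\diam\times Q^\diam,\qquad(\kappa,q)\longmapsto(\kappa^{-1}q,\phi(q)).
\]
By (V2), it remains to see that this map is universally open.

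With $L^\diam$ in place of $\mathcal K$, the map comes from a perfectly smooth morphism. Use the coordinates $e$ and split off the first $a$ Teichm\"uller digits. Then $\mathcal K\to L^\diam$ becomes the projection from the product of an open subsheaf of $L^\diam$ with $n$ copies of the sheaf $T\mapsto J_T$. Over an affinoid perfectoid base, the latter sheaf is the union of the infinite products of balls $[\varpi^{1/p^i}]W(\CO^+)$. Each of these is universally open over the base. Hence so is their union.
\end{proof}

\subsection{Proof of Theorem \ref{main}, part 2)}
Let $\Spf B\to\sM_\CH$ be an \'etale chart with a framed pair $(h,g)$ of finite level, as in Proposition \ref{chart}. We check the hypotheses of Proposition \ref{alg} for the pull-backs to $\Spd B$ of $\bar\CQ$, of $\bar\CQ\setminus\CQ$, and of the generic fiber of $\CM_\CG$.

The element $h$ defines a point of $L(F_B)$. By Lang's theorem, the equation \eqref{lang} defines a finite \'etale $F_B$-scheme. By tilting and \cite[Prop.~5.4.53]{GR}, the rings $F_B$, $\tilde B[1/p]$ and $B_\infty[1/p]$ have the same finite \'etale covers. These covers are therefore split. So the solutions are disjoint sections $q_1,\dots,q_l\in Q(F_B)$. Let $\delta>0$ be a lower bound for their mutual distances.

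Let $\gamma\in\Gamma$, and let $y$ be a point of $\Spd B_\infty$ of characteristic $0$. Let $\kappa$ be the unique element with $(h_{y\gamma},g_{y\gamma})=(h_y,g_y)\cdot\kappa$. Then $(y\gamma,q)$ and $(y,\kappa q)$ have the same image in $\bar\CQ$. In particular, $\kappa q_j(y\gamma)$ is one of the points $q_i(y)$. If $\gamma$ is near $1$, then uniformly in $y$ we have
\[
{\rm dist}(q_j(y\gamma),q_j(y))<\delta,\qquad{\rm dist}(\kappa q,q)<\delta\quad\text{for all }q\in\BP(C).
\]
The first inequality holds because $\Gamma$ acts continuously on $F_B$. The second holds by Proposition \ref{rigid}(ii). So $\kappa q_j(y\gamma)=q_j(y)$, and $\gamma$ preserves each graph.

By Proposition \ref{alg}, the closure of the generic fiber of $\CM_\CG$ in $\bar\CQ$ is represented, over each chart, by a weakly normal flat projective formal scheme. By Lemma \ref{glue} it is represented by a formal algebraic space $\ov\sM_\CG$, proper over $\sM_\CH$. Its generic fiber is normal and finite \'etale over that of $\sM_\CH$ as a diamond, hence also as a rigid space \cite[Prop.~10.2.3]{SW}.

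The restriction of $\bar\CQ$ to $X^\diam$ comes from a closed subscheme of a perfect projective bundle over $X$. By \cite[Prop.~18.3.1]{SW}, the perfection of $(\ov\sM_\CG)_\red$ maps to this scheme. The map is universally closed, separated and universally injective, hence integral. So $\ov\sM_\CG$ is a formal scheme, by Lemma \ref{glue}.

The preimage of $\bar\CQ\setminus\CQ$, with its reduced structure, is a closed formal subscheme $\sZ\subset\ov\sM_\CG\otimes_Ok$. Finally, $\CM_\CG$ is closed in $\CQ$, and it is topologically flat by Proposition \ref{flat}. Therefore
\[
\CM_\CG=\ov\sM{}_\CG^\diam\cap\CQ=(\ov\sM{}_\CG^{\rm ad}\setminus\sZ^{\rm ad})^\diam .
\]
This completes the proof. \qed

\subsection{Proof of Corollary \ref{levels}}
Choose $\CH$ with $K\subset\CH(\BZ_p)$. Let $\CG$ be a principal congruence group scheme of $\CH$ such that $K'=\CG(\BZ_p)$ is contained in $K$. It has connected fibers, so the generic fiber of $\ov\sM_\CG$ is $\Sht_{K'}(G,b,\mu)$, cf.\ \cite[\S23.3]{SW}. Normalize $\ov\sM_\CG$ and take the Stein factorization over $\sM_\CH$. The result is normal, flat, finite over $\sM_\CH$, and has the same generic fiber. By \cite[Thm.~7.4.1]{dJ}, its functions over an affine open of $\sM_\CH$ are the power-bounded functions on the corresponding part of the generic fiber. Hence $K/K'$ acts on it, and the quotient is the required model. \qed

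\section{Proof of Theorem \ref{converse}}\label{s:conv}

By Theorem \ref{main}, it suffices to show that 3) implies 1). We take $C^\sharp$ to be the completed algebraic closure of $\br E$.

\subsection{Reduction to an affine homogeneous space}
Let $(h,g)$ be a framed pair over $C$, and let $q$ be a solution of \eqref{lang}. The pair and the point $q\in\bar Q(O_C)$ define a morphism $\Spd O_C\to\bar\CQ$. Since $\CM_\CG$ is a formal scheme, the restriction of this morphism to the dense subsheaf $\Spa(C,O_C)$ also extends to $\Spd O_C\to\CM_\CG\subset\CQ$. The two extensions agree, because $\bar\CQ$ is separated. Thus:
\begin{equation}\label{integral}
\text{for every framed pair over $C$, all solutions of \eqref{lang} lie in $Q(O_C)$.}
\end{equation}

Replace $\CG$ by its neutral component $\CG^\circ$, and replace $\CH$ by a minimal parahoric between $\CG^\circ$ and $\CH$. The new $Q$ is finite over the old one, so \eqref{integral} persists. Now $L$ and $L'$ are connected, and $L'$ lies in no proper parabolic $\BF_p$-subgroup of $L$. By the Borel--Tits theorem, the image of $L'$ in the reductive quotient of $L$ is reductive. So $L/L'R_u(L)$ is affine. The fibers of $Q\to L/L'R_u(L)$ are homogeneous under a unipotent group. Hence $Q$ is affine.

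We shall show that $L'$ contains a Borel subgroup of $L$. Then $L'=L$, so $\CG^\circ$ is parahoric. The original group $\CG(\br\BZ_p)$ normalizes this parahoric subgroup and contains it with finite index. It is therefore quasi-parahoric.

\subsection{Leaving the basic locus}
Call $l\in L(C)$ \emph{good} if all solutions of $l\phi(q)=q$ lie in $Q(O_C)$. Call it \emph{strongly good} if every element of $L(O_C)l$ is good.

\begin{lemma}\label{good}
Every $h\in\CH(A_C[1/\xi])$ with $[h^{-1}]\in\BM_\CH$ is strongly good.
\end{lemma}

\begin{proof}
The solutions form a finite \'etale cover of $L$. Take generators of $\CO(Q)$ and form their characteristic polynomials for this cover. Their coefficients are finitely many functions $c\in\CO(L)$, and $l$ is good exactly when all $|c(l)|\le1$.

Write $c(l'l)=\sum c'_i(l')c''_i(l)$, with the $c_i'$ linearly independent over $\BF_p$. Since $L$ is smooth and connected, the supremum of $|c(l'l)|$ over $l'\in L(O_C)$ equals $\max_i|c''_i(l)|$, and so does the supremum over those $l'$ which reduce to $1$. Hence $l$ is strongly good exactly when all $|c_i''(l)|\le1$, and it suffices to test on $l'$ which reduce to $1$. Strong goodness is invariant under left multiplication and under $\phi$-conjugation by $L(O_C)$. So for $h$ as in the statement, it depends only on the $\CH(O_{C^\sharp})$-orbit of $[h^{-1}]$.

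We may assume that $b$ represents the element of length zero in the admissible set of $\mu^{-1}$. Then $m_0=[b^{-1}]$ lies in the closure of every $\CH_k$-orbit in $M_k$. Suppose that $[h^{-1}]$ reduces to $m_0$. By \eqref{cart}, after multiplying $h$ on the left by an element of $\CH(A_C)$, we may assume that $(h,1)$ is a framed pair. Then so is $(\kappa h,1)$ for all $\kappa\in K(J_C)$. By \eqref{integral}, $h$ is strongly good.

Let $\Spf B$ be an \'etale neighborhood of $m_0$ in the $p$-adic completion of $M$, with a lift $h_B$ as in Lemma \ref{lift}. We have $c_i''(h_B)\in F_B$. Take a high $p$-power root of this element, and use $\tilde B^\flat/p^\flat=B_\infty/p$. We find $f\in B_\infty[1/p]$ such that, at every point of characteristic $0$, $|c_i''(h_B)|\le1$ is equivalent to $|f|\le1$.

By the previous step, the coefficients of the minimal polynomial of $f$ are bounded by $1$ on the tube of $m_0$. They lie in $B[1/p]$, and by \cite[Thm.~7.4.1]{dJ} also in the completed local ring at $m_0$. So they lie in the local ring itself. Thus strong goodness holds whenever $[h^{-1}]$ reduces into a certain Zariski neighborhood of $m_0$. This neighborhood meets every orbit.
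\end{proof}

\subsection{Shtukas from a torus}
Let $S\subset G$ be a $\BQ_p$-torus which is maximal split over $\br\BQ_p$ and whose apartment contains the facet of $\CH$. From now on $T$ denotes its centralizer, a maximal torus, and $\mathcal T\subset\CH$ is the connected N\'eron model of $T$. The image of $\mathcal T(W(\cdot))$ in $L$ is a product $\bar S\times T^u$. Here $\bar S$ is a maximal torus of $L$, the group $T^u$ is unipotent, and $\bar S\times T^u$ is the centralizer of $\bar S$. Choose a Borel $\BF_p$-subgroup $\bar S\ltimes U$ of $L$.

Let $F\subset C^\sharp$ be a finite Galois extension of $\BQ_p$ which splits $T$, with uniformizer $\pi$. Each $\mu'\in X_*(T)$ in the class of $\mu$ gives a norm map $N_{\mu'}:{\rm Res}_{O_F/\BZ_p}\BG_m\to\mathcal T$. The ring $A_C\otimes_{\BZ_p}O_F$ is a product of rings of ramified Witt vectors. The kernel of its map to $O_{C^\sharp}$ is generated by the element $\xi_F$ which is $[\pi^\flat]-\pi$ in one factor and $1$ in the others.

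The element $h=N_{\mu'}(\xi_F)^{-1}\in\mathcal T(A_C[1/\xi])$ satisfies $[h^{-1}]=[\mu'(\xi)]$. By Lang's theorem, its image in $L(C)$ is $z\phi(z)^{-1}$ for some $z=z_sz_u\in\bar S(C)\times T^u(C)$. Lemma \ref{good} now gives
\begin{equation}\label{torus}
zq\in Q(O_C)\quad\text{for all }q\in Q(\BF_p).
\end{equation}

\smallskip
\emph{Step 1: $\bar S$ fixes every $q\in Q(\BF_p)$.} Embed $Q$ as a closed orbit in a representation of $L$ over $\BF_p$, and write $q=\sum q_\chi$ as a sum of non-zero weight vectors for $\bar S$. The set of these weights $\chi$ is Galois stable. Since $T^u$ is unipotent, $|z_uq_\chi|\ge1$. So \eqref{torus} gives $\langle\chi,\lambda_{\mu'}\rangle\ge0$, where $\lambda_{\mu'}\in X_*(S)_\BQ$ is the valuation of $z_s$.

Let $\bar\mu'\in X_*(S)_\BQ$ be the average of $\mu'$ under inertia. Let $\phi$ act on valuations as $p\sigma$, where $\sigma$ generates the Galois action. The equation for $z$ gives
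\[
\lambda_{\mu'}=c_0\,(p\sigma-1)^{-1}\bar\mu',
\]
with $c_0>0$ independent of $\mu'$. The sum $\lambda$ of the $\lambda_{\mu'}$ over all $\mu'$ is central. As $\langle\chi,\lambda\rangle\ge0$ for all $\chi$, the orbit of $q$ under a positive multiple of $\lambda$ has a limit in $Q$. This limit is a fixed point. A central torus with a fixed point acts trivially on a homogeneous space, so $\langle\chi,\lambda\rangle=0$. Hence $\langle\chi,\lambda_{\mu'}\rangle=0$ for all $\chi$ and $\mu'$. By hypothesis the elements $\sigma^i\bar\mu'$ span $X_*(S)_\BQ$. Therefore every $\chi$ is zero.

\smallskip
\emph{Step 2: $U\subset L'T^u$.} Write the neutral component of $L'\cap(\bar S\ltimes U)$ as $\bar S\ltimes U_1$. By Step 1 it contains all the $U(\BF_p)$-conjugates of $\bar S$, and there are $p^{\dim U/T^u}$ of these. On the other hand, it has exactly $p^{\dim U_1/(U_1\cap T^u)}$ maximal tori defined over $\BF_p$. So the closed $U_1$-orbit of the base point in $U/T^u$ has full dimension. Thus $U=U_1T^u$.

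\smallskip
\emph{Step 3: $T^u\subset L'$.} Put $D=T^u/(T^u\cap L')$. As an orbit of a unipotent group, $D$ is closed in the affine scheme $Q$. By \eqref{torus} for $q=q_0$, the image of $z$ in $D(C)$ lies in $D(O_C)$. Hence so does the image of $h$.

Let $f:W_{O_F}(\cdot)^\times\to D$ be induced by $N_{\mu'}$ on the distinguished factor. It kills Teichm\"uller units, because $D$ is unipotent. So the morphism $\BA^1\to D$, $x\mapsto f(1-\pi[x])$, takes an integral value at $x=1/\pi^\flat$. It is defined over $k$, and $D$ is affine. It is therefore constant, equal to $1$.

For $p\nmid j$, the element $1-\pi^j[x^j]$ is the product of the elements $1-\pi[\zeta x]$ with $\zeta^j=1$. So $f$ kills all elements $1-\pi^j[x]$ with $x\in k$ and $p\nmid j$. These generate the principal units topologically. Indeed, $k$ is algebraically closed, so $p$-th powers cover each step of the unit filtration whose index is divisible by $p$. Thus $f$ is trivial. Frobenius permutes the factors transitively, so $N_{\mu'}((O_F\otimes\br\BZ_p)^\times)$ has trivial image in $D(k)$.

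Let $N:T_1\to T$ be the product of the $N_{\mu'}$ over all $\mu'$, so that $T_1$ is a product of copies of ${\rm Res}_{F/\BQ_p}\BG_m$. By hypothesis, $N$ is a surjection with torus kernel, followed by an isogeny of degree $m$ prime to $p$. Tori over $\br\BQ_p$ have trivial ${\rm H}^1$, so $N(T_1(\br\BQ_p))$ contains all $m$-th powers. The quotient of $T_1(\br\BQ_p)$ by its group of units is finitely generated, and we have just seen that the units map trivially to $D(k)$. Hence $D(k)=D(k)^m$ is finitely generated. Since $D$ is connected and unipotent, $D=1$.

\smallskip
The three steps show that $L'$ contains the Borel subgroup $\bar S\ltimes U$. This proves Theorem \ref{converse}. \qed

\end{document}
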